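\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem*{theor}{Main Theorem}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\def\C{{\mathbb C}}
\def\R{{\mathbb R}}
\def\Q{{\mathbb Q}}
\def\Z{{\mathbb Z}}
\def\N{{\mathbb N}}
\def\K{{\mathbb K}}
\def\D{{\mathbb D}}
\def\p{{\mathbb P}}
\def\cR{{\mathcal R}}
\def\cO{{\mathcal O}}
\def\hh{\widehat{h}}

\title[The sharp error term for canonical heights of subvarieties]{The sharp error term in the variation of canonical heights of subvarieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f_t$ be a family of polarized endomorphisms and $Y_t$ a family of subvarieties, parametrized by a curve over a number field. Gauthier and Vigny proved that $\hh_{f_t}(Y_t)=\hh_{f_\eta}(Y_\eta)h(t)+o(h(t))$.

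We show that $\hh_{f_t}(Y_t)$ is a Weil height of the parameter up to $o(\log\log h(t))$, and that this is optimal: the error term cannot be divided by any computable function increasing to infinity, even for lines in a projective space. In particular, the analogue for subvarieties of Tate's theorem with bounded error is false.
\end{abstract}

\maketitle

\section{Introduction}

Let $S$ be a smooth projective curve over a number field $\K$, with generic point $\eta$. Following \cite{GV}, we consider a family $(\mathcal X,f,\mathcal L)$ of polarized endomorphisms of degree $d\geq2$ over $S$, and an irreducible subvariety $\mathcal Y\subsetneq\mathcal X$ dominating $S$. We write $S^0_{\mathcal Y}$ for the open set over which the family is regular and $\mathcal Y$ is flat. For $t\in S^0_{\mathcal Y}(\bar\Q)$, the fiber $Y_t$ has a canonical height $\hh_{f_t}(Y_t)$ in the sense of Zhang \cite{Zh}. The generic fiber has a canonical height $\hh_{f_\eta}(Y_\eta)$ over $\K(S)$. Let $h_S\geq0$ be a height of degree $1$ on $S$.

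\medskip

When $\mathcal Y$ is a section, Call and Silverman \cite{CS} obtained
\begin{equation}\label{eq:GV}
\hh_{f_t}(Y_t)=\hh_{f_\eta}(Y_\eta)\,h_S(t)+o(h_S(t)).
\end{equation}
They asked whether the left-hand side is a Weil height on $S$ up to $O(1)$, as Tate \cite{Ta} had shown for elliptic surfaces. Positive answers include abelian schemes (see \cite{Ca}), polynomials \cite{I1,FG} and totally Fatou points on $\p^1$ \cite{DM}. For arbitrary sections, Ingram \cite{I2} lowered the error in \eqref{eq:GV} to $O(h_S^{2/3})$, and to $O(h_S^{1/2})$ when $S=\p^1$.

In positive relative dimension, Ingram \cite{I3} gave explicit estimates for divisors of $\p^N$, and Mavraki and Schmidt \cite[Appendix A]{MS} proved a height inequality. Gauthier and Vigny \cite{GV} then established \eqref{eq:GV} for every $\mathcal Y$. Our result determines the size of the error.

\begin{theor}
\emph{(1)} For any $(\mathcal X,f,\mathcal L)$ and $\mathcal Y$ as above, there is an $\R$-divisor $\Delta$ on $S$ of degree $\hh_{f_\eta}(Y_\eta)$ such that, for all $\varepsilon>0$ and all $t\in S^0_{\mathcal Y}(\bar\Q)$,
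\[h_\Delta(t)-\varepsilon\log\log(h_S(t)+3)-C(\varepsilon)\leq\hh_{f_t}(Y_t)\leq h_\Delta(t)+C.\]

\emph{(2)} Let $\psi:\N\to\N_{>0}$ be computable, non-decreasing and unbounded. There are a family of endomorphisms $f_t$ of a projective space and a family of lines $Y_t$, parametrized by $\p^1$ and defined over $\Q$, such that
\[\hh_{f_t}(Y_t)\leq\hh_{f_\eta}(Y_\eta)\,h(t)-\frac{\log\log h(t)}{\psi(t)}\]
for infinitely many positive integers $t$.
\end{theor}

Over $\p^1$, the error in \eqref{eq:GV} is thus $o(\log\log h)$. Over any curve it is $O(h_S^{1/2})$, by N\'eron's comparison of heights of equal degree \cite[\S9.3]{BG}. Part (2) shows that $t\mapsto\hh_{f_t}(Y_t)$ need not be a Weil height for any $\R$-divisor. Taking the product with a power map of $\p^{q-1}$ gives such examples in every relative dimension $q\geq1$; we claim no sharpness for sections. Some restriction on $\psi$ is necessary. Indeed, there are only countably many families, so (1) and a diagonal argument produce one unbounded $\psi$ for which (2) fails.

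\medskip

Both parts concern the places $v$ at which $t$ is close to a degenerate parameter, say $0$, and the discs of radius $|t|_v^D$ around $t$. By the product formula, the local defects are summable in $v$ at $t=0$ (a related summability appears in \cite{DM}). Their means at depth $D$ then add up to $o(D)$. The main step for (1) is that the $n$-th iterate contributes essentially $d^{-cD}$ below depth $D$ (Proposition~\ref{prop:nearby}). Only $O(\log h_S(t))$ iterates matter, which leads to $D\asymp\log\log h_S(t)$.

For (2), we construct a family in which many zeros of a Chow form cluster at depth $D$, at many primes simultaneously. It is driven by a counter machine. Simulating machines by maps which contract their own errors is an idea from computability theory \cite{GCB}; see also \cite{Pos} for a simulation by polynomial maps.

\section{Local heights of subvarieties in families}\label{sec:local}

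\subsection{Resultants and canonical heights}

By \cite[Corollary~2.2]{Fa}, a power of $L_\eta$ embeds $X_\eta$ in a projective space to which $f_\eta$ extends. We may discard finitely many parameters, enlarge $\K$ and treat components separately. So we assume that $X_\eta=\p^N$ and that $\mathcal Y$ is geometrically irreducible.

Put $Y=Y_\eta$ and $q=\dim Y$. Fix a homogeneous lift $F$ of $f$, a Chow form of $Y$, and forms $Q_1,\dots,Q_{N-q}$ vanishing on $Y$ with generically independent differentials. Choose a finite set $\Sigma\subset S(\K)$ outside which these data have regular coefficients, $\mathrm{Res}(F)$ is invertible, and the Chow form specializes to that of $Y_t$. Positive constants $c,C$ depend only on such fixed choices and may change from line to line.

Given tuples of forms $\mathbf P_0,\dots,\mathbf P_q$, each of a single degree, and tuples of variables $u=(u_0,\dots,u_q)$, let
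\[\cR(\mathbf P_0,\dots,\mathbf P_q):=\mathrm{Res}_Y(u_0\cdot\mathbf P_0,\dots,u_q\cdot\mathbf P_q)\]
be the resultant on $Y$, normalized by the Chow form; see \cite{DKS}. At a non-archimedean place, $\|\cdot\|_v$ is the maximum norm on vectors and the Gauss norm on polynomials in $u$. At an archimedean place we use the Euclidean norm on vectors. There, $\log\|\cR\|_v$ is the expectation of $\log|\cR(u)|_v$ for independent complex Gaussian variables, scaled so that $\mathbb E\log|u_{lk}|=0$. By Jensen's formula, $\|\cR\|_v$ is at least the absolute value of the lexicographically leading coefficient. Hence, with $n_v=[\K_v:\Q_v]/[\K:\Q]$,
\begin{equation}\label{eq:product}
\sum_vn_v\log\|\cR\|_v\geq0\qquad\text{for }0\neq\cR\in\K[u].
\end{equation}

Suppose that none of the tuples $\mathbf P_1,\dots,\mathbf P_q$ has a base point on $Y$. If $\mathbf P,\mathbf P'$ have degrees $e,e'$, the Poisson formula for resultants gives
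\begin{equation}\label{eq:poisson}
\frac{\log\|\cR(\mathbf P,\mathbf P_1,\dots)\|}{e}-\frac{\log\|\cR(\mathbf P',\mathbf P_1,\dots)\|}{e'}
=\int_Y\Big(\frac{\log\|\mathbf P\|}{e}-\frac{\log\|\mathbf P'\|}{e'}\Big)\bigwedge_{l=1}^q\mathbf P_l^*\omega .
\end{equation}
Over $\C$, $\omega$ is the Fubini--Study form. At other places the measure is that of Chambert-Loir \cite{CL}. It counts the solutions of $u_l\cdot\mathbf P_l=0$, $1\leq l\leq q$, over the Gauss point in $u$.

The polynomial $\cR_n:=\cR(F^n,\dots,F^n)$ is a Chow form of $f^n_*Y$. Set
\[G_{n,v}(t):=\frac{\log\|\cR_n(t)\|_v}{(q+1)d^{n(q+1)}\deg Y},\qquad \varphi_t:=\frac1d\log\|F_t\|_v-\log\|\cdot\|_v .\]
Let $\mu_{n,i,t}$ be the probability measure on $Y_t$ proportional to $((f_t^n)^*\omega)^{q-i}\wedge((f_t^{n+1})^*\omega)^i$. By \eqref{eq:poisson},
\begin{equation}\label{eq:increment}
G_{n+1,v}-G_{n,v}=d^{-n}I_{n,v},\qquad I_{n,v}(t):=\frac1{q+1}\sum_{i=0}^q\int\varphi_t\circ f_t^n\,d\mu_{n,i,t}.
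\end{equation}
So $G_{n,v}$ has a limit $G_v$, and $\hh_{f_t}(Y_t)=\sum_vn_vG_v(t)$. In such sums, an average over the conjugates of $t$ is always understood.

The same construction at a place $p$ of $\K(S)$ gives numbers $G_{n,p}=G_p+O(d^{-n})$, which vanish for $p\notin\Sigma$. We put
\[\Delta_n:=\sum_pG_{n,p}[p],\qquad\Delta:=\sum_pG_p[p],\qquad\text{so that }\deg\Delta=\hh_{f_\eta}(Y_\eta).\]

\subsection{Potentials near a degenerate parameter}

Fix $p\in\Sigma$ and a uniformizer at $p$, which we also denote by $t$. By Eisenstein's theorem \cite[\S11.4]{BG}, it identifies a $v$-adic neighbourhood of $p$ with a disc $\D_v=\{|t|_v<r_v\}$, where $r_v=1$ for almost all $v$. At the remaining places, which include the archimedean ones, we take $r_v\leq e^{-10}$ small enough for the estimates below to hold on the doubled disc. Put
\[\lambda:=-\log|t|_v,\qquad\rho_v:=-\log r_v,\qquad\D'_v:=\{0<|t|_v<r_v^2\}.\]
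Each of our finitely many non-zero coefficients, and $\mathrm{Res}(F)$, has absolute value between $e^{-C\lambda}$ and $e^{C\lambda}$ on $\D_v^*$. Consequently
\begin{equation}\label{eq:crude}
|\varphi_t|,\ |I_{n,v}|,\ |G_{n,v}|\leq C\lambda\quad\text{on }\D_v^*.
\end{equation}
Moreover $(t,x)\mapsto f_t^j(x)$ is $e^{Cj\lambda}$-Lipschitz at scale $|t|$, with similar bounds for second derivatives over $\C$. Outside the discs $\D'_v$ of all the points of $\Sigma$, the functions in \eqref{eq:crude} and the Weil functions of these points are $O(\rho_v)$.

\begin{lemma}\label{lm:max}
Let $0\neq\cR\in\K(S)[u]$ be holomorphic on every $\D_v^*$, of order $\nu\leq A$ at $p$, with $\log\|\cR\|_v\leq A\lambda+c_v$ on $\D_v^*$. Then $W_v:=2A\rho_v+c_v-\log\|t^{-\nu}\cR\|_v$ is non-negative and superharmonic on $\D_v$, and $\sum n_vW_v(0)\leq\sum n_v(2A\rho_v+c_v)$.
\end{lemma}

\begin{proof}
Apply the maximum principle to $t^{-\nu}\cR$, and \eqref{eq:product} to its value at $0$.
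\end{proof}

In particular, for a suitable $C$, the functions $C\rho_v+G_{n,p}\lambda-G_{n,v}$ are non-negative and superharmonic, and the weighted sum of their values at $0$ is bounded in $n$. They converge locally uniformly on $\D_v^*$ to
\[V_v:=C\rho_v+G_p\lambda-G_v.\]
Thus $0\leq V_v\leq C\lambda$, and $V_v$ extends superharmonically to $\D_v$. Taking means on circles centered at $0$ and using Fatou's lemma, we find $\sum n_vV_v(0)<\infty$. We also record that
\begin{gather}
G_{n,v}\leq\lambda_{\Delta_n,v}+C\rho_v\quad\text{on }S\setminus\Sigma,\label{eq:upper}\\
\hh_{f_t}(Y_t)=h_\Delta(t)-\sum_{p\in\Sigma}\ \sum_{v:\ t\in\D'_v}n_vV_v(t)+O(1),\label{eq:defect}
\end{gather}
where $\lambda_{\Delta_n,v}$ is the Weil function of $\Delta_n$ obtained by linearity.

For $t\in\D'_v$ and an integer $D\geq2$, let $M_DW(t)$ be the mean of $W$ on the circle $|t'-t|=|t|^D$. At a non-archimedean place, this is the value at the corresponding Berkovich point.

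\begin{lemma}\label{lm:mean}
Let $W\geq0$ be superharmonic on $\D_v$, with $W(0)<\infty$. Then $M_DW\leq CD\,W(0)$ on $\D'_v$, with $C$ absolute. If moreover $W=O(\lambda)$, then $\sup_{\D'_v}M_DW=o(D)$ as $D\to\infty$.
\end{lemma}

\begin{proof}
Write $W$ as a non-negative harmonic function plus the Green potential of a measure $\nu$ (see \cite{BR} for the Berkovich disc). Then $\int\log(r_v/|a|)\,d\nu(a)\leq W(0)$. Let $E_t=\{|a|\leq2|t|\}$, without the factor $2$ if $v$ is non-archimedean. By Harnack's inequality, the harmonic part and the mass outside $E_t$ contribute at most $CW(0)$. For $a\in E_t$, the mean of the Green function is at most $D\lambda\leq4D\log(r_v/|a|)$. Hence
\[M_DW(t)\leq CW(0)+4D\int_{E_t}\log\frac{r_v}{|a|}\,d\nu(a).\]
This gives the first claim. The integral tends to $0$ with $t$. Away from $0$, the hypothesis $W=O(\lambda)$ bounds $M_DW$ independently of $D$. The second claim follows.
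\end{proof}

\section{Comparing nearby fibers}

\subsection{Most sheets extend over large discs}

Fix $0\leq m\leq n$ and $0\leq i\leq q$. Put $j=n-m$, $Z=f^m(Y)$ and $\mu_t=\mu_{n,i,t}$. A matrix $A\in\mathrm{GL}_{N+1}(\Q)$ defines affine coordinates $x=(x_1,\dots,x_N)$ on $\p^N$. Set
\[w=(x_1,\dots,x_q),\qquad b_v=\log^+\|A\|_v+\log^+\|A^{-1}\|_v.\]
When $w$ is generically finite on $Z$, let $a_\alpha=\partial^\alpha x/\alpha!$, for $\alpha\in\N^{q+1}$, be the Taylor coefficients of $x|_Z$ in the variables $(t,w)$. For an integer $K$, set
\[\Theta:=\sup_\alpha\ \log^+\big(|t|^K\|a_\alpha\|^{1/(|\alpha|+1)}\big),\]
with the maximum norm. The point of the next statement is that its bound involves $d^m$ rather than $d^n$.

\begin{proposition}\label{prop:sheets}
One can choose $K\leq C(j+1)$, a matrix $A$ with $\sum n_vb_v\leq C(n+1)$, and superharmonic functions $W_v\geq0$ on $\D_v$ with $\sum n_vW_v(0)\leq C(d^m+n)$, such that
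\[\int\Theta\circ f_t^m\,d\mu_t\leq W_v(t)\]
for all $v$ and all but finitely many $t\in\D_v^*(\C_v)$.
\end{proposition}

\begin{proof}
Let $m_1,\dots,m_q\in\{n,n+1\}$ be the iterates defining $\mu_t$, and let $\delta=d^{m_1+\dots+m_q}\deg Y$.

\emph{Step 1: the $t$-adic place.} Let $\Omega=\overline{\Q(u)}$. The $\delta$ solutions $y\in Y$ of the equations $u_l\cdot F^{m_l}(y)=0$ are generic points of $Y$, and are given by Puiseux series over $\Omega$. Fix one, and write $z=f^m(y)$ in a standard chart where its coordinates are integral.

For each $l$, let $\eta_l$ be the entry of $u_l$ which multiplies a largest coordinate of $F^{m_l}(y)$. Solving the $l$-th equation gives $\eta_l=\chi_l(z)$, where $\chi_l$ does not involve $\eta=(\eta_1,\dots,\eta_q)$. By the chain rule, $\|d\chi_l(z)\|\leq|t|^{-C(j+1)}$. The matrix $\partial z/\partial\eta$ is integral, and $d\chi\cdot\partial z/\partial\eta$ is the identity. So some $q\times q$ minor of $\partial z/\partial\eta$ has absolute value at least $|t|^{C(j+1)}$.

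It follows that, for $A$ outside a hypersurface of bounded degree, $x(z)$ is integral and $|\det\partial w/\partial\eta|\geq|t|^{C(j+1)}$. There are $\delta$ solutions, so one integer matrix $A$ with entries $O(\delta)$ works for all of them. It satisfies $\sum n_vb_v\leq C(n+1)$.

Substituting $(t(1+\epsilon_0),\eta+\epsilon)$ for $(t,\eta)$ in $x(z)$ gives a local parametrization of the total space of $Z$ by power series in $(\epsilon_0,\epsilon)$ with integral coefficients. Inverting $(\epsilon_0,\epsilon)\mapsto(t,w)$, we get
\begin{equation}\label{eq:tadic}
\|a_\alpha(z)\|\leq|t|^{-K(|\alpha|+1)}\quad\text{for all }\alpha,\qquad K\leq C(j+1).
\end{equation}

\emph{Step 2: denominators.} Write $AF^m=(B_0,\dots,B_N)$ and
\[J:=B_0\det\frac{\partial(Q_1,\dots,Q_{N-q},B_0,\dots,B_q)}{\partial y}.\]
This form has degree $O(d^m)$. Where $J\neq0$, the functions $t,B_0,\dots,B_q$ are local coordinates on the cone over $\mathcal Y$. The derivations in $t$ and $w$ are $J^{-1}$ times polynomial vector fields. By induction, $J^{2|\alpha|+1}\,a_\alpha\circ f^m$ is given on $Y$ by forms whose coefficients are holomorphic on $\D_v^*$.

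Near a point with $\|y\|=1$, the equations of this local inversion are bounded by $e^{C(d^m\lambda+b_v)}$. Put $\varrho=|J(y)|e^{-C(d^m\lambda+b_v)}$. The implicit function theorem applies on a polydisc of radius $\varrho^{C}$, and bounds $x$ there by $\varrho^{-C}$. By Cauchy's inequalities, there is an integer $C_1\geq2$ with
\begin{equation}\label{eq:cauchy}
\log\big\|J^{C_1(|\alpha|+1)}a_\alpha\circ f^m\big\|\leq C(|\alpha|+1)(d^m\lambda+b_v)\qquad\text{when }\|y\|=1.
\end{equation}

\emph{Step 3: the other places.} For a tuple $\mathbf P$ of degree $e$, set
\[\langle\mathbf P\rangle:=\delta^{-1}\log\|\cR(\mathbf P,F^{m_1},\dots,F^{m_q})\|_v=\int\log\frac{\|\mathbf P(y)\|}{\|y\|^e}\,d\mu_t+O(e\lambda),\]
where we used \eqref{eq:poisson}. The same formula at the places of $\K(S)$ shows that $\cR(J,F^{m_1},\dots)$ has poles of order $O(\delta d^m)$ on $\Sigma$ and none elsewhere. So its order $\delta\nu$ at $p$ satisfies $\nu\leq Cd^m$.

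For $k\geq1$, consider the tuple
\[\mathbf P=J^{C_1k!}\cdot\Big(1,\ \big(t^{K(|\alpha|+1)}a_\alpha\circ f^m\big)^{k!/(|\alpha|+1)}\Big)_{|\alpha|<k},\]
where powers are taken coordinatewise. By \eqref{eq:tadic} and \eqref{eq:poisson}, its resultant has order exactly $C_1k!\,\delta\nu$ at $p$. By \eqref{eq:cauchy} and Lemma~\ref{lm:max},
\[\langle\mathbf P\rangle\leq C_1k!\big(C(d^m\rho_v+b_v)+\nu\log|t|\big).\]
On the other hand, $\langle\mathbf P\rangle-C_1k!\langle J\rangle$ is at least $k!$ times the integral of $\Theta\circ f_t^m$, with the supremum restricted to $|\alpha|<k$. Letting $k\to\infty$ gives the inequality of the proposition with
\[W_v=C_1\big(C(d^m\rho_v+b_v)+\nu\log|t|-\langle J\rangle\big).\]
Lemma~\ref{lm:max}, applied to $\cR(J,F^{m_1},\dots)$, gives the properties of $W_v$.
\end{proof}

\begin{proposition}\label{prop:nearby}
There are $c>0$ and $D_1$ with the following property. For all $n\geq0$ and $D\geq D_1$, the numbers $\beta_v(n,D):=\sup_{\D'_v}|M_DI_{n,v}-M_{2D}I_{n,v}|$ satisfy
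\[\sum_vn_v\beta_v(n,D)\leq C\big(d^{\,n-cD}+n+1\big).\]
\end{proposition}

\begin{proof}
It suffices to treat one summand $I(t)=\int\varphi_t\circ f^n_t\,d\mu_t$. Apply Proposition~\ref{prop:sheets} with $j=\min(n,\lfloor cD\rfloor)$, where $c$ is small and $D_1$ is large, so that $K\leq D/30$. We show that
\[|M_DI(t)-M_{2D}I(t)|\leq C(W_v(0)+b_v+\rho_v).\]
If $\lambda\leq b_v$, this follows from \eqref{eq:crude}. We thus assume $b_v<\lambda$, so that $A$ distorts distances by at most $e^{C\lambda}$.

Take $t_1,t_2$ with $|t_1-t|=|t|^{2D}$ and $|t_2-t|=|t|^D$. Avoiding a finite set, we may assume that $Z_{t_1},Z_{t_2}$ are reduced and that $w$ is generically \'etale on them. Then $I(t_l)$ is the integral of $\varphi_{t_l}\circ f^j_{t_l}$ for the probability measure $\nu_l=(f^m_{t_l})_*\mu_{t_l}$ on $Z_{t_l}$.

Call $z\in Z_{t_1}$ \emph{good} if $\Theta(z)\leq D\lambda/30$. The other points have $\nu_1$-mass at most $30W_v(t_1)/(D\lambda)$. At a good point, $\|a_\alpha\|\leq e^{(|\alpha|+1)D\lambda/10}$. Summing the Taylor series at $t_2$, with $w$ fixed, gives a point $\Phi(z)\in Z_{t_2}$ at distance at most $e^{-D\lambda/3}$ from $z$. We claim that
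\begin{equation}\label{eq:transport}
|I(t_1)-I(t_2)|\leq C\lambda\,\nu_1(\text{not good})+C\rho_v.
\end{equation}

Suppose first that $v$ is archimedean. Discard the null set of points whose $w$-coordinate lies in the branch locus over $t_1$ or $t_2$. Then $\Phi$ is injective by analytic continuation. It is locally the restriction of a biholomorphism which is $e^{-D\lambda/3}$-close to the inclusion in the $C^1$ sense. The function $\varphi_t\circ f_t^j$ and the form on $\p^N$ defining $\nu_l$ have $C^1$ norms at most $e^{C(j+1)\lambda}$ in $(t,x)$. For $c$ small, $\Phi$ therefore preserves the integrand up to $e^{-D\lambda/4}$ uniformly, and the measure up to $e^{-D\lambda/4}$ in total variation. Both measures have mass $1$, so \eqref{eq:transport} follows.

Suppose now that $v$ is non-archimedean. The measure $\nu_l$ is supported on finitely many points of the Berkovich space, all generic for the Zariski topology. The mass of $z$ is computed as follows \cite{CL}. Let $T$ be the closure of the reduction of $(f^j_{t_l}(z),f^{j+1}_{t_l}(z))$. Up to a normalization independent of $l$, the mass is the $(q-i,i)$-degree of $T$ times the degree of the residue field of $\mathcal H(z)$ over the function field of $T$.

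Let $z$ be a good point of the support. Then $\Phi(z)$ is an $\mathcal H(z)$-valued point with the same generic coordinate $w$, so $w$ is \'etale at $\Phi(z)$. The Taylor series re-expanded at $t_2$ thus has coefficients in $\mathcal H(\Phi(z))$, and its sum at $t_1$ is $z$. Hence $\Phi$ is injective and $\mathcal H(\Phi(z))=\mathcal H(z)$. By the Lipschitz bound, $z$ and $\Phi(z)$ give the same reduction and the same value of the integrand. So they carry the same mass, and \eqref{eq:transport} follows again.

Finally, average \eqref{eq:transport} over $t_1$ and $t_2$, or take them generic if $v$ is non-archimedean. Lemma~\ref{lm:mean} gives $M_{2D}W_v\leq CD\,W_v(0)$, which concludes the proof.
\end{proof}

\subsection{From nearby fibers to variation of heights}

\begin{theorem}\label{tm:bound}
For each $p\in\Sigma$ and $\varepsilon>0$, we have
\[\sum_{v:\ t\in\D'_v}n_vV_v(t)\leq\varepsilon\log\log(h_S(t)+3)+C(\varepsilon).\]
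\end{theorem}

\begin{proof}
Let $t\in\D'_v$. Our norm of $\cR_n$ and the maximum of its coefficients agree up to a factor $\exp(Cd^{nq}\rho_v)$. By \eqref{eq:crude}, this maximum lies between $\exp(\pm Cd^{n(q+1)}\lambda)$ on $|t'-t|\leq|t|^2$. Cauchy's inequalities then give
\[|G_{n,v}(t')-G_{n,v}(t)|\leq Cd^{-n}\rho_v\qquad\text{if }|t'-t|\leq|t|^{D}\text{ and }D\geq Cd^{n(q+1)}.\]
In particular $|I_{n,v}-M_DI_{n,v}|\leq C\rho_v$ as soon as $D\geq Cd^{(n+1)(q+1)}$. From any $D\geq D_1$, this range is reached after $O(n+1)$ doublings. By Proposition~\ref{prop:nearby},
\[\sum_vn_v\sup_{\D'_v}|I_{n,v}-M_DI_{n,v}|\leq C\big(d^{\,n-cD}+(n+1)^2\big).\]

We use this for $n<n^*:=\lceil\log_d(h_S(t)+3)\rceil$, and \eqref{eq:crude} for $n\geq n^*$. Note that $M_D\lambda=\lambda$ and $\sum n_v\lambda\leq C(h_S(t)+1)$. After increasing $D_1$ to handle $G_{0,v}$, we obtain from \eqref{eq:increment}
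\[\sum_{v:\ t\in\D'_v}n_vV_v(t)\leq\sum_vn_v\sup_{\D'_v}M_DV_v+Cn^*d^{-cD}+C.\]
Since $\sum n_vV_v(0)<\infty$, Lemma~\ref{lm:mean} and dominated convergence show that the first term on the right is $o(D)$. It remains to take $D=\max(D_1,\lceil c^{-1}\log_dn^*\rceil)$.
\end{proof}

\section{A family driven by a counter machine}\label{sec:family}

We turn to part (2). The notation of the previous section is no longer in use.

Here is the idea. The line is parametrized by a coordinate $c$, and another coordinate $x$ starts from a value $s$. For the $t$-adic norm, the dynamics of $c$ is usually expanding and is coded by digits. Time is cut into rounds. In a rare round, a long string of zero digits determines $x$ modulo $t^D$. This produces clusters of diameter $|t|^D$ among the roots $s$ of a Chow form. Over many rounds, a definite proportion of the roots falls in such clusters, and different clusters are different modulo $t$. They are therefore seen by different primes.

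\subsection{The schedule}

A \emph{counter machine} has finitely many states and finitely many counters with values in $\N$. At each step it changes its state and adds $-1$, $0$ or $1$ to each counter, according to its state and to which counters vanish. We write $\delta_i(n)$ for the value of counter $i$ at time $n$.

A \emph{round} is an interval of $10D$ consecutive times. When discussing one round, we number its times $0,\dots,10D-1$. Given a sequence of rounds, $A_1,\dots,A_6$ are the sets which meet each round in
\[A_1=[2D,3D),\quad A_2=[0,2D],\quad A_3=\{0\},\quad A_4=[1,5D],\quad A_5=\{8D\},\quad A_6=\{3D-1,8D\},\]
and contain no other time.

\begin{lemma}\label{lm:schedule}
There is a counter machine whose run is divided into epochs $k=1,2,\dots$ as follows. Epoch $k$ comes with integers $D$ and $R=2^{kD}$, and contains times $n_0$, $n_*=n_0+D$ and $n_1=n_0+R^2$, such that:
\begin{enumerate}
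\item $D\geq2^{k^2}$, $\psi(D)\geq2^{k^2}$ and $R^5\leq n_0\leq CR^5$;
\item during the epoch, $\delta_0$ vanishes exactly at $n_0$;
\item $\delta_1,\dots,\delta_6\geq D^2$ on $[n_0-D^2,n_*]$;
\item there are $R$ consecutive rounds in $(n_*,n_*+CDR)$ for which
\[\min(D,\delta_i(n))=\min(D,\mathrm{dist}(n,A_i))\qquad(1\leq i\leq6,\ n_0\leq n\leq n_1).\]
\end{enumerate}
\end{lemma}

\begin{proof}
Counter machines compute all recursive functions \cite{Mi}, and spare counters can record running times. The machine finds a $D$ satisfying the first two inequalities, and increases it so that the time elapsed is $O(D)$. It computes $D^2,R,R^2,R^5$ in $O(R^5)$ steps and sets $\delta_1,\dots,\delta_6$ to $D^2$. It waits $R^5$ steps, lowers $\delta_0$ from $1$ to $0$ for one step, waits $D$ steps, and lowers $\delta_1,\dots,\delta_6$ to $D$.

Two counters passing $D$ units back and forth form a clock of period $D$. The functions in (4) have slopes $0,\pm1$, and their break points are within one step of a tick. So finitely many states suffice to follow them, while another counter counts the rounds. The machine then waits $R^2$ steps.
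\end{proof}

Let $\varpi=t^{2d+2}$ and $H(y)=3y^2-2y^3$. The points $0$ and $1$ are superattracting fixed points of $H$. We encode the configuration at time $n$ by a vector $\mathbf g$, with a coordinate $g_i$ for each counter and a coordinate $e_j$ for each state:
\begin{equation}\label{eq:code}
g_i=\varpi^{\delta_i(n)}(1+\varpi\tilde g_i),\qquad e_j=\mathbf 1_{\{\text{the state is }j\}}+\varpi\tilde e_j.
\end{equation}
Applying $H\circ H$ to the coordinates of $\mathbf g$ gives the inputs of the transition rule modulo $\varpi^4$. By multilinear interpolation, there are integer polynomials $P_{e_j}(\mathbf g)$ and $P_{i,\epsilon}(\mathbf g)$ which, modulo $\varpi^4$, are the indicators of ``the next state is $j$'' and ``counter $i$ changes by $\epsilon$''. Put $P_{g_i}=g_i\sum_{|\epsilon|\leq1}\varpi^\epsilon P_{i,\epsilon}$. These polynomials have degrees independent of $d$. We fix an odd $d>40$ which exceeds their degrees by at least $4$.

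\subsection{The family}

On the affine space with coordinates $\mathbf y=(x,c,w,z,\kappa,\mathbf g)$, put $\ell=1+g_5\kappa(z-1)$ and consider the map
\begin{equation}\label{eq:map}
\begin{aligned}
x'&=(x^d+t^2g_5)/\ell+g_6/2,\\
c'&=\big(c^d-t^{2-2d}(1-g_1)(c-x)\big)/\ell,\\
w'&=\big(1-(t^2c)^{d-1}+\varpi^3w^d\big)/\ell,\\
z'&=z+g_2(c-z)+\varpi^3z^d/\ell,\\
\kappa'&=g_3+(1-g_3)(1-g_4+g_4w)H(\kappa)+\varpi^3\kappa^d/\ell,\\
y'&=P_y(\mathbf g)+\varpi^3y^d/\ell\qquad\text{for each coordinate $y$ of }\mathbf g.
\end{aligned}
\end{equation}
Here $w$ reads the digits of $c$, $\kappa$ remembers whether they were all zero, and $z$ stores a value of $c$. In terms of \eqref{eq:code}, the last line reads
\begin{equation}\label{eq:driver}
\tilde g_i'=\tilde g_i+\varpi(\ast+\ast/\ell),\qquad\tilde e_j'=\varpi(\ast+\ast/\ell),
\end{equation}
where each $\ast$ is a polynomial in $\tilde{\mathbf g}=(\tilde g_i,\tilde e_j)$ over $\Z[t]$.

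Let $F$ be the homogenization in degree $d$ of $(\ell,\ell\mathbf y')$. It has no non-trivial zero when $t\neq0$. Indeed, at infinity it is a diagonal power map. At a finite zero we would have $\ell=0$, hence $g_5=0$ by the last line of \eqref{eq:map}, hence $\ell=1$.

Let $F^0$ be defined in the same way, but with $\ell=1$ and with $g_1,\dots,g_6$ replaced by $0$ in the first five lines. Let $\Gamma$ be the homogenization in degree $d-1$ of $t^{-10}(g_0w)^{20}$. Our family is given by
\[\mathbf F(\mathsf X,\mathsf U):=\big(F^0(\mathsf X),\ F(\mathsf U)+\Gamma(\mathsf X)\,\mathsf X\big).\]
It defines an endomorphism $f_t$ of degree $d$ of a projective space for every $t\neq0$. The first component evolves on its own. The second one copies it, and becomes dominant, when $\Gamma$ is large.

Let $Y_{t,s}$ be the line, parametrized by $c$, on which $\mathsf U=0$ and $\mathsf X=(1,s,c,0,0,0,\mathbf g_0)$. Here $\mathbf g_0$ encodes the initial configuration, with $\tilde{\mathbf g}_0=0$. We set
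\[Y_t:=Y_{t,2+t}.\]
To form Chow forms, we use as homogeneous coordinates the first three coordinates of $\mathsf U$, and $t^4$ times each of the other coordinates of $(\mathsf X,\mathsf U)$.

\section{Clusters of roots of the Chow form}

Fix an epoch $k$, with $k$ large; constants do not depend on $k$. The sets $A_i$ are those of this epoch. Put
\[a=d^D,\qquad b=d^{5D+1},\qquad m=d^{n_*},\qquad\theta=t^{1/a},\qquad\Omega=\overline{\Q(u)}.\]
We look for solutions $(s,c)$ over $\Omega((\theta))$ of
\begin{equation}\label{eq:terminal}
u_0\cdot\mathbf F^{n_1+1}=u_1\cdot\mathbf F^{n_1+1}=0\quad\text{on }Y_{t,s}.
\end{equation}

\subsection{Model orbits}

Let $(\bar x_{n_1},\bar c_{n_1})$ solve $u_{l0}+u_{l1}x+u_{l2}c=0$ for $l=0,1$. A \emph{model orbit} consists of digits $\omega_n$ with $\omega_n^d=\omega_n$, for $n<n_1$ outside $A_1$, and of elements $\bar x_n\in\Omega$, $\bar c_n\in\Omega\,\theta^{\Z}$ for $0\leq n<n_1$. A round is \emph{successful} if its $4D$ digits at times in $[0,5D)$ vanish. We require:
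\begin{itemize}
\item $\omega_{n_0-1}=0$, while $\omega_{n_0'-1}\neq0$ for the time $n_0'$ of each earlier epoch;
\item for $n\notin A_1$, $\bar c_n=\omega_nt^{-2}$ if $\omega_n\neq0$, and $\bar c_n=\bar x_n$ if $\omega_n=0$;
\item for $n\in A_1$, $\bar c_n^{\,d}=\bar c_{n+1}$;
\item $\bar x_{n+1}=\bar x_n^d+\frac12\mathbf 1_{A_6}(n)$, except at time $8D$ of a successful round, where instead $y\,(\bar x_{8D+1}-\frac12)=\bar x_{8D}^d$ with $y:=\bar c_{2D}$.
\end{itemize}
In a successful round we thus have
\begin{equation}\label{eq:round}
\bar x_{3D}=y^a,\qquad y^{ab}=y\,\big(\bar x_{8D+1}-\tfrac12\big).
\end{equation}
We call such a round an \emph{exit} if $y=0$. In an exit we then redefine $\bar c_{2D}:=t^2/(\bar x_{8D+1}-\frac12)$.

\begin{lemma}\label{lm:models}
\emph{(1)} We have $\bar x_n=0$ exactly at the times $3D\leq n\leq8D$ of the exits. The other values are transcendental if no exit follows. Otherwise $2\bar x_n$ is an algebraic integer, all conjugates of $\bar x_n$ have modulus at most $2$, and $1<|\bar x_n|_2<2$.

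\emph{(2)} At least $\frac12d^{2n_1-k}$ model orbits have an exit.

\emph{(3)} Two model orbits with an exit and with the same $\bar x_{n_*}$ have their first exit in the same round. Until then they have the same values $\bar x_n$ for $n\geq n_*$, the same successful rounds and the same values of $y$.
\end{lemma}

\begin{proof}
Part (1) follows by descending induction, since $|x|_2<2$ implies $|x-\frac12|_2=2$. In particular no $\bar x_n$ equals $\frac12$.

For (2), construct the model orbits backwards, choosing in each round the digits first. By (1), each equation to be solved has simple roots. In a successful round, the values $\bar x_{3D},\dots,\bar x_{8D}$ and $\bar c_{2D},\dots,\bar c_{3D}$ are determined by one of the $ab$ roots $y$ of \eqref{eq:round}. In an unsuccessful round there are also $ab$ choices for them. So there are $d^{2n_1}$ sequences, of which a proportion at least $d^{-k}$ satisfies the first requirement. The rounds are exits independently, with probability $d^{-4D}/(ab)=d^{-10D-1}$. As $R=2^{kD}$, the claim holds for $k$ large.

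For (3), suppose that the two orbits have the same $\bar x_{3D}$ in some round, with no earlier exit. If this value is $0$, both exit. Otherwise $\log_2|\bar x_{3D}|_2$ equals $a/(ab-1)$ if the round is successful, and $1/b$ if it is not. So the round has the same type for both. If it is successful, then $y'=\zeta y$ with $\zeta^a=1$, and
\[\bar x'_{8D+1}-\bar x_{8D+1}=(\zeta^{-1}-1)\,y^{ab-1}.\]
Since $a$ is odd, the right-hand side has $2$-adic absolute value $2$ unless $\zeta=1$. By (1), $\zeta=1$, and we can pass to the next round.
\end{proof}

\subsection{From model orbits to true orbits}

For each odd prime $p$, extend the $p$-adic Gauss norm of $\Q(u)$ to $\Omega$, and let $\cO_p$ be the valuation ring.

\begin{proposition}\label{prop:shadow}
Each model orbit gives a solution $(s,c)$ of \eqref{eq:terminal} with $s=\bar x_0+O(t^2)$, and distinct model orbits give distinct solutions. There is a positive integer $B$ with $\log\log B\leq CR^4$ such that $s\in\cO_p[[(t/B)^{1/a}]]$ for all these solutions and all odd $p$.
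\end{proposition}

\begin{proof}
Write $\bar c_n=r_nc_n^\circ$, with $r_n$ a power of $\theta$ and $c_n^\circ\in\Omega$, taking $r_n=1$ if $\bar c_n=0$. We introduce unknowns $\xi_n,\gamma_n$ for $0\leq n\leq n_1$, and set
\[x_n=\bar x_n+t\xi_n,\qquad c_n=r_n(c_n^\circ+t\gamma_n),\qquad(s,c)=(x_0,c_0).\]
We work in $\mathcal A=\Omega[\xi,\gamma][[\theta]]$, and $O(t^e)$ denotes an element of $t^e\mathcal A$. All other quantities are defined by forward recursion. The estimates of Steps 1 and 2 are proved together by induction on $n$.

\emph{Step 1: passing from $\mathsf X$ to $\mathsf U$.} Let $\mathsf X_n$ be the first component of the $n$-th iterate and $\mathsf U_n$ the second component of the $(n+1)$-th. Then $\mathsf U_n=F(\mathsf U_{n-1})+\Gamma_n\mathsf X_n$, where $\Gamma_n=\Gamma(\mathsf X_n)$. Let $\mathbf y_n=(x_n,c_n,\dots)$ be the affine coordinates of $\mathsf X_n$ for $n\leq n_*$, and those of $\mathsf U_n$ for $n>n_*$. In this step we divide the coordinate $g_i$ at time $n$ by $\varpi^{\delta_i(n)}$. The coefficients of $F$ and $F^0$ are then $O(\varpi^{-2})$. We claim that
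\begin{equation}\label{eq:handover}
\text{for $n\geq n_*$, $\mathbf y_{n+1}$ is the image of $\mathbf y_n$ under \eqref{eq:map}, up to $O(t^{10D})$.}
\end{equation}

For $n\leq n_*$ we have $\mathsf X_n=O(t^{-2})$. By the first requirement on digits, $\Gamma_{n_0}=t^{-10}(1+O(t))$, and $\Gamma_n=O(t^{10})$ for the other $n\leq n_*$. Write $\mathsf U_n=\varrho_n\mathsf X_n+\mathsf E_n$, where $\varrho_0=\Gamma_0$, $\mathsf E_0=0$ and
\[\varrho_{n+1}=\varrho_n^d+\Gamma_{n+1},\qquad\mathsf E_{n+1}=F(\varrho_n\mathsf X_n+\mathsf E_n)-F^0(\varrho_n\mathsf X_n).\]
Before $n_0$, both $\varrho_n\mathsf X_n$ and $\mathsf E_n$ are $O(t^8)$, and $F$ contracts this ball by a factor $O(t)$. On $[n_0-D^2,n_*]$, the coefficients of $F-F^0$ are $O(\varpi^{D^2-2})$. Hence $\mathsf E_{n_0}=O(t^{D^2})$. For $n_0\leq n\leq n_*$ we have $\varrho_n=t^{-10d^{n-n_0}}(1+O(t))$, and each step multiplies the bound on $\mathsf E_n/\varrho_n$ by $t^{-C}$. So $\mathsf E_{n_*}/\varrho_{n_*}=O(t^{D^2-CD})$.

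After $n_*$, we have $\mathsf X_n,\Gamma_n\mathsf X_n=O(t^{-Cd^{n-n_*}})$. By Step 2, each $\ell_n$ is a unit of $\mathcal A$ or $t^2$ times a unit. So the first coordinate of $\mathsf U_n$ is a unit times $t^{-e}$, with $e\geq9d^Dd^{n-n_*}$. This proves \eqref{eq:handover}. It also shows that \eqref{eq:terminal} becomes $u_{l0}+u_{l1}x_{n_1}+u_{l2}c_{n_1}=O(t^2)$.

\emph{Step 2: the auxiliary coordinates.} By \eqref{eq:map} and \eqref{eq:driver},
\[\tilde{\mathbf g}_n=O(1),\qquad c_n,\ z_n,\ w_n,\ 1/\ell_n=O(t^{-2}),\qquad\kappa_n\in\{0,1\}+O(t).\]
Consider a round. We have $\kappa_1=1+O(t)$. For $0\leq n<5D$, we have $w_{n+1}=O(t)$ if $n$ carries a non-zero digit, and $w_{n+1}=1+O(t)$ otherwise. So $\kappa_{5D+1}$ is, modulo $t$, the indicator of success. Iterating $H$ makes this true modulo $\varpi$ at time $8D$. Also $z_n=c_{2D}+O(t^{2d})$ for $2D<n\leq8D$. Therefore $\ell_n=1+O(t^{2d})$, except at time $8D$ of a successful round, where $\ell_{8D}=c_{2D}+O(t^{2d})$.

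\emph{Step 3: the equations for $x$ and $c$.} There remain $2n_1+2$ equations. After normalization, and up to $O(t)$, they are $\xi_{n_1}=\gamma_{n_1}=0$ and
\[\begin{array}{ll}
\gamma_n=\xi_n&\text{if }\omega_n=0,\\
(d-1)\gamma_n=0&\text{if }\omega_n\neq0,\\
\gamma_{n+1}=d(c_n^\circ)^{d-1}\gamma_n&\text{for $n\in A_1$, outside exits},\\
\gamma_{n+1}=0&\text{for $n\in A_1$, in an exit},\\
\xi_{n+1}=d\bar x_n^{d-1}\xi_n&\text{except at time $8D$ of a successful round},\\
\xi_{8D+1}=d\bar x_{8D}^{d-1}y^{-1}\xi_{8D}-\bar x_{8D}^dy^{-2}\gamma_{2D}&\text{in a successful round with }y\neq0,\\
\xi_{8D+1}=-(\bar x_{8D+1}-\frac12)^2\gamma_{2D}&\text{in an exit}.
\end{array}\]
This linear system has only the zero solution, as one sees by going backwards from $n_1$. In a successful round with $y\neq0$, the unknowns $\gamma_{2D},\dots,\gamma_{3D}$ and $\xi_{3D},\dots,\xi_{8D}$ are multiples of $\gamma_{2D}$, and
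\begin{equation}\label{eq:linear}
\xi_{8D+1}=(ab-1)y^{ab-2}\gamma_{2D}.
\end{equation}
In an exit, $\xi_{8D+1}$ determines $\gamma_{2D}$, and $\xi_{3D}=\gamma_{3D}=0$. All other steps are immediate from Lemma~\ref{lm:models}(1).

The system therefore has the form $(\xi,\gamma)=t\,\Psi(\xi,\gamma)$, with $\Psi$ a vector over $\mathcal A$. It has a unique solution in $t\,\Omega[[\theta]]$. The leading terms of the resulting orbit determine the model orbit, which gives injectivity.

\emph{Step 4: denominators.} Consider the non-zero algebraic values $\alpha$ taken by $y$ and by $\bar x_n$, $n\geq n_*$, over all model orbits. They form a Galois-stable set with at most $d^{CR^2}$ elements. Let $\Xi=2d(d-1)(ab-1)\prod|2\alpha|$. This is an integer with $\log\Xi\leq d^{CR^2}$. Every non-zero $\bar x_n$ or $c_n^\circ$, and its inverse, lies in $\Xi^{-ab}\cO_p$; the transcendental ones are units.

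Let $\mathcal A_e=\Xi^{-e}\cO_p[\xi,\gamma][[\theta/\Xi^e]]$. Products of two elements of $\mathcal A_e$ lie in $\mathcal A_{2e}$. A unit in $\mathcal A_e$ whose constant term has its inverse in $\Xi^{-e}\cO_p$ has its inverse in $\mathcal A_{3e}$. Exact division by $\theta^j$ maps $\mathcal A_e$ to $\mathcal A_{(j+1)e}$. No denominator occurs up to time $n_*$. Afterwards we perform $O(R^2)$ such operations, with $j\leq d^{CR^2}$. Inverting the linear system costs a further factor $\Xi^{Cabn_1}$. So $\Psi$ has entries in $\mathcal A_e$ with $e\leq\exp(CR^4)$. The solution then lies in $\cO_p[[\theta/\Xi^e]]$, and we take $B=\Xi^{ae}$.
\end{proof}

\subsection{The diameter of the clusters}

Note that $x_{n_*}=s^m$ exactly, since $F^0$ acts on $x$ as the power map.

\begin{proposition}\label{prop:cluster}
If two model orbits have an exit and the same $\bar x_{n_*}$, then the corresponding values of $s^m$ agree modulo $t^D$. This remains true if the two orbits are built from different tuples $u$ of algebraically independent elements of $\Omega$.
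\end{proposition}

\begin{proof}
We use Lemma~\ref{lm:models}(3), whose proof does not involve $u$. We consider only the times from $n_*$ to time $5D$ of the first exit. At these times $\ell_n$ is a unit. Write $\nabla$ for the difference between the two true orbits.

Let $J\subset(t)$ be the ideal of $\Omega[[\theta]]$ generated by $t^D$, by all $\nabla x_n$ and $\nabla\ell_n$, and by the $\nabla c_{2D}$ of the successful rounds before the exit. Write $\equiv$ for congruence modulo $tJ$. It suffices to show that all these differences are $\equiv0$, for then $J=(t^D)$. The errors in \eqref{eq:handover} are negligible modulo $tJ$, and $\nabla\tilde{\mathbf g}_n\equiv0$ by \eqref{eq:driver}.

\emph{The coordinate $\kappa$.} We have $\ell_n\equiv1$ outside the times $7D<n<9D$ of the rounds, since $g_5=O(\varpi^D)$ there. For $6D\leq n\leq9D$, both $g_3$ and $g_4$ are $O(\varpi^D)$, so
\[\kappa_{n+1}=H(\kappa_n)+\varpi^3\kappa_n^d/\ell_n+O(t^{10D}).\]
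In an unsuccessful round this gives $\kappa_n=O(t^{10D})$ on $[7D,9D]$, hence $\ell_n\equiv1$ throughout the round. In a successful round, $H'(\kappa_n)=O(t)$ gives $\nabla\kappa_n\equiv0$ on $[7D,9D]$.

\emph{The coordinate $c$.} Consider a successful round, possibly the exit. For $n$ in $[0,2D)$ or $[3D,5D)$, the digit is zero, and $(1-g_1)(c_n-x_n)\equiv t^{2d-2}(c_n^d-\ell_nc_{n+1})$. Hence
\[\nabla c_n-\nabla x_n\in t^2(\nabla c_n,\nabla c_{n+1})+tJ.\]
Descending from $\nabla c_{5D}=O(t^{-2})$, we find $\nabla c_{3D}\equiv\nabla x_{3D}$. For $2D\leq n<3D$ we have $t^{2-2d}(1-g_1)=-t^4\tilde g_1$, so
\[\nabla c_{n+1}-\nabla(c_n^d)\in(t^4\nabla c_n)+tJ.\]
In the exit, $c_n=O(t)$ at these times. Each step then gains a factor $t$, and we obtain
\begin{equation}\label{eq:pin}
\nabla x_{3D}\equiv\nabla c_{3D}\equiv0\qquad\text{in the exit}.
\end{equation}
In an earlier successful round we obtain $\nabla x_{3D}\equiv ay^{a-1}\nabla c_{2D}$, and $\nabla c_n\in J$ for $0\leq n\leq3D$.

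\emph{The coordinate $z$.} Consider a successful round before the exit. For $0\leq n\leq2D$, we have $\nabla z_{n+1}-\nabla c_n\in(t^2\nabla z_n)+tJ$. So $\nabla z_{2D+1}\equiv\nabla c_{2D}$. Next, $g_2$ is $O(\varpi)$ on $(2D,3D]$ and $O(\varpi^D)$ on $[3D,9D]$. So $\nabla z_n\equiv\nabla c_{2D}$ up to time $9D$. It follows that $\nabla\ell_{8D}\equiv\nabla c_{2D}$, and that $\nabla\ell_n\equiv0$ at all other times.

\emph{The coordinate $x$.} We now have $\nabla x_{n+1}\equiv d\bar x_n^{d-1}\nabla x_n$, except at time $8D$ of a successful round. There, as in \eqref{eq:linear}, $\nabla x_{8D+1}\equiv(ab-1)y^{ab-2}\nabla c_{2D}$. Starting from \eqref{eq:pin} and going both forwards and backwards, we see that all $\nabla x_n$ and $\nabla c_{2D}$ in the definition of $J$ are $\equiv0$. So are the $\nabla\ell_n$.
\end{proof}

\section{Sharpness of the error term}

\begin{theorem}\label{tm:sharp}
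For the family of \S\ref{sec:family} and every large $k$, there is an integer $t\geq D$ such that
\[\log\log h(t)\leq CkD\qquad\text{and}\qquad\hh_{f_t}(Y_t)\leq\hh_{f_\eta}(Y_\eta)\,h(t)-\tfrac18d^{-k}D+C,\]
where $D$ is the integer attached to epoch $k$.
\end{theorem}

\begin{proof}
Let $\mathcal S$ be the set of values $\sigma=\bar x_{n_*}$ of the model orbits with an exit. It is Galois-stable, and $\#\mathcal S\leq d^{CDR}$. The number $\mu(\sigma)$ of such orbits for which $\bar x_0$ is a given $m$-th root of $\sigma$ does not depend on the root, and is Galois-invariant. By Lemma~\ref{lm:models},
\begin{equation}\label{eq:mass}
m\sum_{\sigma\in\mathcal S}\mu(\sigma)\geq\tfrac12d^{2n_1-k}.
\end{equation}
Let $\sigma^*$ be the common truncation modulo $t^D$ of the corresponding series $s^m$. By Proposition~\ref{prop:cluster}, it is fixed by $\theta\mapsto\zeta\theta$ for $\zeta^a=1$, and by every automorphism of $\Omega$ fixing $\sigma$. Hence $\sigma^*\in\Q(\sigma)[t]$, and $\sigma^*=\sigma+O(t^2)$.

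Enlarge $B$ so that it is divisible by $m$ and by $2(\sigma-\sigma')$ for all $\sigma\neq\sigma'$ in $\mathcal S$. We still have $\log\log B\leq CR^4$. Since $m\geq d^{R^5}$, it follows that $\log B=o(m)$.

\emph{Step 1: a local estimate.} Put $n=n_1+1$. Let $\cR(t,s)\in\Z[\frac12][t^{\pm1},s,u]$ be the resultant of the two equations \eqref{eq:terminal}, so that $\cR_n(t)=\cR(t,2+t)$. Write $\cR_n=t^\nu P$, with $P\in\Z[\frac12][t,u]$ and $P(0)\neq0$.

Fix $\sigma\in\mathcal S$ and an odd prime $p$, and put $\Lambda=\cO_p[[(t/B)^{1/a}]]$. A resultant of binary forms vanishes to order at least the number of their common roots. So $\cR(t,s)$ is divisible by $\prod(s-s_\omega)$, where $s_\omega$ runs over the $m\mu(\sigma)$ solutions attached to $\sigma$. This product is monic over $\Lambda$, so the quotient has coefficients in $\Lambda[1/t]$. Group the factors into $\mu(\sigma)$ sets, each containing every $m$-th root of $\sigma$ once, and substitute $s=2+t$. We get
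\[P=Q\prod_{l=1}^{\mu(\sigma)}\phi_l,\qquad\phi_l\in(2+t)^m-\sigma^*(t)+(t/B)^D\Lambda.\]
As $\phi_l(0)=2^m-\sigma\neq0$, the factor $Q$ is a bounded power series in $(t/B)^{1/a}$. The coefficient of $t/B$ in $\phi_l$ is $2^{m-1}mB$, so $\phi_l$ has Gauss norm at least $|B|_p^2$. The Gauss norm is multiplicative, and that of $P$ is at most $1$. Therefore, when $|t|_p<|B|_p$,
\begin{equation}\label{eq:small}
\|P(t)\|_p\leq\Big(|B|_p^{-2}\max\big\{|(2+t)^m-\sigma^*(t)|_p,\ |t/B|_p^D\big\}\Big)^{\mu(\sigma)}.
\end{equation}

\emph{Step 2: choice of the parameter.} Call an odd prime $p$ \emph{useful} if $\eta_p:=|2^m-\sigma|_p<|B|_p^4$ for some $\sigma\in\mathcal S$. This $\sigma$ is unique by the choice of $B$, hence lies in $\Q_p$. The polynomial $(2+BT)^m-\sigma^*(BT)$ is in $\Z_p[T]$, and its derivative at $0$ has absolute value at least $|B|_p^2$. By Hensel's lemma it has a root $T_p$ with $|T_p|_p\leq\eta_p/|B|_p^2$.

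Choose a positive integer $T\leq\prod\eta_p^{-D}$ such that $|T-T_p|_p\leq\eta_p^D$ for all useful $p$, and put $t=BT$. Then $t\geq m\geq D$. Since $\prod\eta_p^{-1}\leq2^{(m+2)\#\mathcal S}$, we have
\[h(t)\leq CDm\,\#\mathcal S\leq d^{n_1}.\]
In particular $\log\log h(t)\leq CkD$.

\emph{Step 3: summing over the primes.} At a useful prime, \eqref{eq:small} gives $\|P(t)\|_p\leq(\eta_p/|B|_p^4)^{D\mu(\sigma)}$. At the other odd primes, $\|P(t)\|_p\leq1$. So, for every odd $p$,
\[-\log\|P(t)\|_p\geq D\sum_{\sigma\in\mathcal S}\mu(\sigma)\log\frac{|B|_p^4}{|2^m-\sigma|_p}.\]
By Lemma~\ref{lm:models}(1), each factor $2^m-\sigma$ of the rational number $\prod(2^m-\sigma)^{\mu(\sigma)}$ has modulus at least $2^{m-1}$ and $2$-adic absolute value at least $1$. The product formula and \eqref{eq:mass} give
\[-\sum_{p\text{ odd}}\log\|P(t)\|_p\geq D\big((m-1)\log2-4\log B\big)\sum_\sigma\mu(\sigma)\geq\tfrac14D\,d^{2n_1-k}.\]
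The proportion of sequences satisfying the first requirement on digits is exactly $d^{-1}(1-1/d)^{k-1}$. For large $k$ it exceeds $d^{2-k}$. So \eqref{eq:mass} holds with an extra factor $d^2$, and the last lower bound can be replaced by $\frac14D\,d^{2n-k}$.

We apply \S\ref{sec:local} with $\Sigma=\{0,\infty\}$ and the standard Weil functions. For odd $p$,
\[G_{n,p}(t)-\lambda_{\Delta_n,p}(t)=\frac{\log\|P(t)\|_p}{2d^{2n}}.\]
At $2$ and $\infty$ we use \eqref{eq:upper}. Replacing $G_{n,v}$ and $\Delta_n$ by their limits costs $O(d^{-n}(h(t)+1))=O(1)$ in total. Summing over all places gives the theorem.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
Part (1) follows from \eqref{eq:defect}, the inequality $V_v\geq0$ and Theorem~\ref{tm:bound}.

For part (2), let $t$ be given by Theorem~\ref{tm:sharp}. By Lemma~\ref{lm:schedule}, $\psi(t)\geq\psi(D)\geq2^{k^2}$ and $D\geq2^{k^2}$. Hence, for $k$ large,
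\[\frac{\log\log h(t)}{\psi(t)}\leq Ck2^{-k^2}D\leq\tfrac18d^{-k}D-C.\]
As $t\geq D$ tends to infinity with $k$, we obtain infinitely many integers $t$.
\end{proof}

\end{document}
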